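\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\title[Generically \'etale families and $K$-homology]{Generically \'etale families and $K$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tel}{tel}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\ra}{\longrightarrow}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathscr{A}}
\newcommand{\calG}{\mathscr{G}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\calM}{\mathscr{M}}
\newcommand{\calQ}{\mathscr{Q}}
\newcommand{\calS}{\mathscr{S}}
\newcommand{\calU}{\mathscr{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\BGL}{\mathrm{BGL}}

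\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
We determine the motivic homotopy type of the good component of the Hilbert scheme of points when the number of points tends to infinity and the ambient variety is fixed. For a smooth affine variety $X$ of dimension at least two, over any field, the limit is the reduced $K$-theory of finite modules on $X$, and the inclusion into the Hilbert scheme becomes a motivic equivalence. In characteristic zero the limit is the degree zero part of the space of $\kgl$-homology of $X$. For an affine space of dimension at least two it is $\BGL$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a variety of dimension $d$, and let $\calU^n_X$ be the space of $n$ unordered distinct points on $X$. The closure $\calG^n_X$ of $\calU^n_X$ in the Hilbert scheme $\calH^n_X$ is called the good, or smoothable, component. Ekedahl and Skjelnes described it as a blow-up \cite{ES}. Rydh and Skjelnes constructed it without the Hilbert scheme, as the space that is universal for generically \'etale families \cite{RS}.

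For a smooth surface the good component is the whole Hilbert scheme, and it is smooth \cite{Fo}. For $d\geq 3$ it is much less accessible. It is a proper subset of $\calH^n_X$ when $n$ is large \cite{Ia}, its universal property does not say which subschemes belong to it, and the conjectures of Haiman about it fail \cite{Er}. This is also an obstacle to studying its topology, since an operation on ideals has no reason to preserve smoothability.

We show that the homotopy type of the good component nevertheless has a simple description in the limit. Let $X$ be affine with $d\geq 2$. We define morphisms $\calG^n_X\ra\calG^{n^+}_X$ that add a disjoint subscheme, and we let $\calG^\infty_X$ and $\calH^\infty_X$ denote the resulting colimits. Let $\widetilde K_X(T)$ be the rank zero part of the $K$-theory of modules on $X\times T$ that are finite and flat over $T$. Our main result, Theorem (\ref{thm:main}), is that for smooth $X$ over any field there are motivic equivalences
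$$\calG^\infty_X\;\simeq\;\calH^\infty_X\;\simeq\;\widetilde K_X .$$
Thus the non-smoothable components make no contribution in the limit. In characteristic zero we identify these spaces with the degree zero part of $\Omega^\infty(\kgl\wedge\Sigma^\infty X_+)$, where $\kgl$ is the effective $K$-theory spectrum (Theorem (\ref{thm:kgl})). This is a theorem of Dold--Thom type, with the good component in place of the symmetric product and $K$-homology in place of homology. For $X=\A^d$, and more generally for Cohen--Macaulay cones, the tautological bundle gives an equivalence $\calG^\infty_X\simeq\BGL$ (Corollary (\ref{cor:cone})).

The closest earlier work is that of Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{HJNTY}. They proved that $\calH^n_{\A^\infty}$ is equivalent to an infinite Grassmannian. Together with results of Bachmann \cite{Ba} they also expressed $\kgl$-homology through the Hilbert scheme of $X\times\A^\infty$, in analogy with Segal's model for $K$-homology \cite{Se}. Their arguments use the infinitely many extra coordinates. For $\A^d$ they compute the cohomology in degrees at most $2d-2n+2$, a range that is empty once $n>d+1$. Here no coordinates are added, and we stay inside the good component. For the plane our result is a homotopical refinement of what the Betti numbers of Ellingsrud and Str\o mme \cite{EllS} suggest.

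Our statements concern the colimit. We do not prove that the homology of $\calG^n_X$ in a given degree is eventually independent of $n$.

The method is as follows. To a finite module $M$ we attach a subscheme, its frame, that depends only on the characteristic polynomials of the coordinates on $M$. The ideal of the frame has many generators, and each choice of generators of $M$ gives a surjection from this ideal onto $M$. The kernel is again an ideal. The point is that this ideal is smoothable whenever $M$ is, because for general $M$ it defines a subscheme of a smooth surface. This reduces the problem from subschemes to modules. For modules, smoothability can be achieved locally on the base by adding a smoothable summand, and so $K$-theory does not detect it.

The homotopy that moves the frame is a form of basic double linkage \cite{LR}. The word frame is borrowed from \cite{Je}, where a different construction is used to prevent deformations. The homotopies in Lemma (\ref{lem:generators}) and Proposition (\ref{prop:algebras}) are adapted from \cite{HJNTY}.

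\subsection*{Structure of the article}
Section 1 treats smoothable modules, and shows that they are cofinal among all modules over a henselian base. In Section 2 we construct the frames and the stabilization maps. Section 3 identifies the stabilized spaces of modules with $K$-theory. The main theorem and its consequences are proved in Section 4, and Section 5 contains the comparison with $\kgl$.

\section{Smoothable modules}

We fix notation and describe two deformations of modules that are used throughout. The aim of the section is Proposition (\ref{prop:cofinal}).

\subsection{Notation}\label{subsec:notation}
Let $k$ be a field. Throughout, $X=\Spec(R)$ is a geometrically integral Cohen--Macaulay affine $k$-variety of dimension $d\geq2$. Smoothness is assumed only where it is stated. We fix a finite and generically \'etale morphism
$$\pi=(x_1,\ldots,x_d):X\ra\A^d .$$
For infinite $k$ a general linear projection will do, and for finite $k$ see \cite[Cor.~16.18]{Ei}. The morphism $\pi$ is flat. Let $e$ be its degree, and put $F=\pi^{-1}(0)$.

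For a $k$-algebra $A$ write $R_A=R\otimes_kA$. A \emph{family of modules} over $T=\Spec(A)$ is an $R_A$-module that is finitely generated and projective over $A$. Its rank is its rank over $A$.

\subsection{Smoothability}\label{subsec:smoothable}
Families of rank $n$ with a basis are represented by an affine scheme $\Rep_n$. Let $\Rep_n^{\sm}$ be the closure of the image of the map $\mathrm{GL}_n\times X^n\ra\Rep_n$ whose values are the direct sums $\bigoplus k(z_i)$ with an arbitrary basis. It is geometrically irreducible. A family over a reduced base is \emph{smoothable} if its geometric fibers lie in $\Rep^{\sm}_n$. This is a closed condition on the base, and it is preserved by direct sums. By a \emph{general} module we mean $\bigoplus k(z_i)$ with $(z_1,\ldots,z_n)$ in a suitable dense open subset of $X^n$.

We will use the following facts.
\begin{enumerate}
\item[(a)] A finite flat subscheme $Z\subseteq X\times T$, with $T$ reduced, defines a morphism to $\calG^n_X$ if and only if $\calO_Z$ is smoothable. Indeed, modules with a basis and a generator form an open subset of a vector bundle over $\Rep_n$. This subset is a $\mathrm{GL}_n$-torsor over $\calH^n_X$, and a cyclic semisimple module is reduced.
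\item[(b)] A finite subscheme is smoothable if it lies on a surface in $X$ that is smooth along its support \cite{Fo}.
\item[(c)] A finite local complete intersection in a smooth variety is smoothable. One adds general linear polynomials in local coordinates to its equations.
\item[(d)] The functors $\pi_*$ and $\pi^*$ preserve smoothability, as one checks on general modules. In particular $\calO_F$ is smoothable.
\end{enumerate}

\subsection{Two deformations}\label{subsec:deformations}
Let $0\to M'\to M\to M''\to0$ be an exact sequence of families over $T$. The Rees module $M'[t]+tM[t]\subseteq M[t]$ is a family over $T\times\A^1$. It equals $M$ where $t$ is invertible, and its fiber at $t=0$ is $M'\oplus M''$. We call it the \emph{splitting deformation}. It is smoothable if $M$ is.

Let $N$ be a family of modules on $\A^d$, and let $N_t$ be obtained by multiplying the action of every coordinate by $t$. Then $\pi^*N_t$ equals $\pi^*N$ at $t=1$ and $\calO_F\otimes_kN$ at $t=0$, where in the latter $N$ is only a vector bundle on $T$. We call it the \emph{scaling deformation}. It is smoothable if $N$ is.

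\begin{lemma}\label{lem:padding}
Let $X$ be smooth, let $K$ be a field extension of $k$, and let $M$ be a finite module on $X_K$ supported at a closed point $z$. Then $M\oplus K(z)^{m}$ is smoothable for all large $m$.
\end{lemma}

\begin{proof}
Let $u_1,\ldots,u_d$ be regular parameters at $z$. The module $M$ is a quotient of a direct sum of copies of $\calO_{X_K,z}/(u_1^a,\ldots,u_d^a)$, for some $a$. This direct sum is smoothable by (\ref{subsec:smoothable})(c). If $M'$ is the kernel, then $M\oplus M'$ is smoothable by the splitting deformation. Splitting a composition series of $M'$ in the same way, we find that $M\oplus K(z)^{m}$ is smoothable when $m$ is the length of $M'$. Finally $K(z)$ is itself a complete intersection, so further copies may be added.
\end{proof}

\begin{prop}\label{prop:cofinal}
Let $X$ be smooth, and let $A$ be a $k$-algebra that is a noetherian henselian local domain. For every family $M$ over $A$ there is a smoothable family $S$ over $A$ such that $M\oplus S$ is smoothable.
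\end{prop}

\begin{proof}
Let $K$ be the fraction field and $\kappa$ the residue field of $A$. Let $I\subseteq R_A$ be the radical of the annihilator of $M$. Then $V(I)$ is finite over $A$, and its generic fiber is the reduced support of $M_K$. By the Chinese remainder theorem, and after clearing denominators, there are $g_1,\ldots,g_d\in I$ that generate the maximal ideal of $X_K$ at every point $z$ of that support.

We choose $f_i\in g_i+I^2$ successively, so that $f_1,\ldots,f_i$ cut out a subset of codimension $i$ in $X_\kappa$. The components of the subset cut out by $f_1,\ldots,f_{i-1}$ have positive dimension, so their primes do not contain $I^2$. Hence some element of the coset $g_i+I^2$ avoids all of these primes \cite[Thm.~124]{Ka}, and we take it as $f_i$.

The scheme $V(f_1,\ldots,f_d)$ has finite closed fiber, and it is flat over $A$ along this fiber. As $A$ is henselian, it is the disjoint union of a finite flat $A$-scheme $C$ and a scheme with empty closed fiber. Since $V(I)$ is finite over $A$, it lies in $C$. The scheme $C_K$ is a local complete intersection, and its local ring at each $z$ is $K(z)$. Thus $S=\calO_C^{\,m}$ is smoothable. By Lemma (\ref{lem:padding}) the generic fiber of $M\oplus S$ is smoothable for large $m$, and then so is $M\oplus S$.
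\end{proof}

\section{Frames}

In this section we turn a module with generators into a subscheme of $X$. Applied to a subscheme $Z$, the construction is homotopic to adding a subscheme disjoint from $Z$.

\subsection{The frame of a module}\label{subsec:frame}
Fix $n\geq1$ and put $r=r(n)=\binom{n+d-1}{d}$. In $k[y_1,\ldots,y_d]$ let $\fm=(y_1,\ldots,y_d)$ and
$$\fa=(y_1,y_2)^r+(y_3,\ldots,y_d).$$
Let $p=(p_1,\ldots,p_d)$ be monic polynomials of degree $n$ in one variable over $A$, and put $P_i=p_i(x_i)\in R_A$. The morphism
$$P=(P_1,\ldots,P_d):X_A\ra\A^d_A$$
is finite and locally free of rank $en^d$. Therefore $B(p)=P^{-1}(V(\fa))$ is finite and locally free over $A$, of rank
$$b=en^d\tbinom{r+1}{2}.$$
We have $\calO_{B(p)}=\pi^*N(p)$, where $N(p)$ is the structure sheaf of the same construction on $\A^d$. The $A$-module $N(p)$ has a basis that is natural in $p$. It consists of the elements $x_1^{a_1}\cdots x_d^{a_d}P_1^iP_2^j$ with all $a_l<n$ and $i+j<r$.

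For general $p$ the morphism $P$ is \'etale along $P^{-1}(0)$. Then $B(p)$ lies on the surface $P_3=\cdots=P_d=0$, which is smooth along $P^{-1}(0)$. Hence $B(p)$ is smoothable for general $p$, and so for all $p$. The same holds for $N(p)$.

Now let $M$ be a family of rank $n$, and let $p_i$ be the characteristic polynomial of $x_i$ acting on $M$. By the Cayley--Hamilton theorem every $P_i$ annihilates $M$. For a parameter $s$ we put
$$B_s(M)=B(p_1-s,p_2,\ldots,p_d),$$
and we let $J_s$ denote its ideal. We call $B_0(M)$ the \emph{frame} of $M$. When $s$ is invertible, $B_s(M)$ is disjoint from the support of $M$.

\subsection{Stabilization}\label{subsec:stab}
Put $n^+=n+b$. For a family of modules $M$, and for a finite flat subscheme $Z$, of rank $n$ we define
$$\sigma(M)=M\oplus\calO_{B_1(M)},\qquad \sigma(Z)=Z\sqcup B_1(\calO_Z).$$
These operations preserve smoothability, and $\calO_{\sigma(Z)}=\sigma(\calO_Z)$. With $n_0=e$ and $n_{j+1}=n_j^+$, all $n_j$ are divisible by $e$. We define
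$$\calG^\infty_X=\operatorname{colim}_j\calG^{n_j}_X,\qquad \calH^\infty_X=\operatorname{colim}_j\calH^{n_j}_X,$$
with transition maps $\sigma$.

\subsection{The subscheme of a module with generators}\label{subsec:alpha}
Let $m=(m_0,\ldots,m_r)$ generate $M$ as an $R_A$-module. Since $P$ is flat, we have
$$J_0/(P_1,\ldots,P_d)J_0=(\fa/\fm\fa)\otimes_k\calO_{P^{-1}(0)}.$$
This module is free over $\calO_{P^{-1}(0)}$, with basis $P_1^{r-j}P_2^j$ for $0\leq j\leq r$, and $P_3,\ldots,P_d$. As $M$ is a module over the same ring, there is a unique surjection $\varphi:J_0\ra M$ with
$$\varphi(P_1^{r-j}P_2^j)=m_j,\qquad \varphi(P_3)=\cdots=\varphi(P_d)=0 .$$
Let $\alpha(M,m)\subseteq X_A$ be defined by the kernel of $\varphi$. There is an exact sequence
\begin{equation}\label{eq:extension}
0\ra M\ra\calO_{\alpha(M,m)}\ra\calO_{B_0(M)}\ra0 .
\end{equation}
Consequently $\alpha(M,m)$ is finite and locally free of rank $n^+$, and its formation commutes with base change.

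\begin{prop}\label{prop:alpha}
If $M$ is smoothable, then $\alpha(M,m)$ is smoothable.
\end{prop}

\begin{proof}
The pairs $(M,m)$ with $M$ in $\Rep^{\sm}_n$ form an open subset of a vector bundle over $\Rep^{\sm}_n$. We may therefore assume that $k$ is algebraically closed and that $M=\bigoplus k(z_i)$ is general.

The roots $x_l(z_1),\ldots,x_l(z_n)$ of $p_l$ are then distinct, for each $l$. For any indices $i_1,\ldots,i_d$ the functions $x_1(z_{i_1}),\ldots,x_d(z_{i_d})$ on $X^n$ are algebraically independent. Hence the $n^d$ points of $\A^d$ where all $p_l$ vanish lie outside the branch locus of $\pi$. It follows that $P$ is \'etale along $P^{-1}(0)$, which is the support of $\alpha(M,m)$.

The kernel of $\varphi$ contains $P_3,\ldots,P_d$. Thus $\alpha(M,m)$ lies on a surface that is smooth along its support, and (\ref{subsec:smoothable})(b) applies.
\end{proof}

\begin{prop}\label{prop:moving}
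Let $Z\subseteq X\times T$ be finite and locally free of rank $n$. There is a subscheme $Z_s\subseteq X\times T\times\A^1$, finite and locally free of rank $n^+$ and natural in $T$, with
$$Z_0=\alpha\big(\calO_Z,(1,0,\ldots,0)\big)\qquad\text{and}\qquad Z_1=\sigma(Z).$$
If $Z$ is smoothable, then so is $Z_s$.
\end{prop}

\begin{proof}
Let $D=R_A[s]/(P_2,\ldots,P_d)$. The element $P_1-s$ is a non-zero divisor in $D$, and the image of $J_s$ in $D$ is generated by $(P_1-s)^r$. Dividing by this element and restricting to $Z$ gives a surjection
$$\psi:J_s\ra D\ra\calO_Z[s].$$
Let $Z_s$ be defined by the kernel of $\psi$. Its structure sheaf is an extension of $\calO_{B_s(\calO_Z)}$ by $\calO_Z[s]$. It is therefore locally free of rank $n^+$ and compatible with base change.

At $s=0$ the map $\psi$ sends $P_1^r$ to $1$, and the other generators listed in (\ref{subsec:alpha}) to $0$. This identifies $Z_0$. Since $P_1$ vanishes on $Z$, we have $(-s)^r\psi(f)=f|_Z$ for every $f\in J_s$. Thus, where $s$ is invertible, $Z_s=Z\sqcup B_s(\calO_Z)$. This identifies $Z_1$. It also proves the last assertion, as smoothability is a closed condition.
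\end{proof}

\section{The $K$-theory of finite modules}

We now apply the stabilization to modules. The resulting spaces turn out to be group completions, and for smooth $X$ it does not matter whether the modules are required to be smoothable.

\subsection{Homotopical conventions}
We work with presheaves of spaces on smooth affine $k$-schemes, and colimits are homotopy colimits. For a presheaf $\mathscr{F}$ put $L\mathscr{F}(T)=|\mathscr{F}(T\times\A^\bullet)|$. A map is an \emph{$\A^1$-equivalence} if $L$ makes it an equivalence. A deformation over $T\times\A^1$ that is natural in $T$ gives a homotopy after applying $L$. Both $\A^1$-equivalences and equivalences on all henselian local rings of smooth schemes are motivic equivalences \cite{MV}.

Let $\calM(T)$ be the groupoid of families of modules over $T$, and let $\calS(T)\subseteq\calM(T)$ be the full subgroupoid of smoothable families. We write $\calM^n$ and $\calS^n$ for the parts of rank $n$, and $\calM^\infty$ and $\calS^\infty$ for their colimits along $\sigma$. Direct sum makes $\calM$ and $\calS$ commutative monoids. Their group completions are denoted
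$$K_X=\calM^{\gp},\qquad K^{\sm}_X=\calS^{\gp},$$
and their rank zero parts $\widetilde K_X$ and $\widetilde K^{\sm}_X$. The presheaf $K_X$ is the direct sum version of the bivariant $K$-theory of Grayson and Walker; see \cite{Gr,GP}.

\subsection{Telescopes}\label{subsec:telescopes}
Let $E$ be a commutative monoid in spaces, let $u$ be a point of $E$, and let $\tel_uE$ be the colimit of $E\ra E\ra\cdots$ along addition of $u$. We need two forms of the group completion theorem. The canonical map $\tel_uE\ra E[u^{-1}]$ is always acyclic \cite[Prop.~3.2]{BEHKSY}. It is an equivalence if the cyclic permutation of $u+u+u$ is homotopic to the identity \cite[Prop.~5.1]{BEHKSY}. Moreover $E[u^{-1}]=E^{\gp}$ as soon as $\pi_0(E)[u^{-1}]$ is a group.

\begin{prop}\label{prop:completion}
The telescopes of $L\calM$ and $L\calS$ with respect to $\calO_F$ are $LK_X$ and $LK^{\sm}_X$. There are compatible equivalences
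$$L\calM^\infty\simeq L\widetilde K_X,\qquad L\calS^\infty\simeq L\widetilde K^{\sm}_X,$$
which send a family $M$ of rank $n$ to $[M]-(n/e)[\calO_F]$.
\end{prop}

\begin{proof}
Fix $T=\Spec(A)$, and let $E$ be $L\calM(T)$ or $L\calS(T)$. The functor $L$ commutes with group completion, since it is a sifted colimit. The cyclic permutation of $\calO_F^3$ is a product of elementary integer matrices, so it is homotopic to the identity in $E$.

Let $M$ be a family over $T$, and let $M'$ be the kernel of the surjection $\pi^*\pi_*M\ra M$. Choose a projective $A$-module $V$ with $M\oplus V\cong A^l$ as $A$-modules. The splitting and scaling deformations give
$$[M]+[M']+[\calO_F\otimes_kV]=[\calO_F\otimes_kM]+[\calO_F\otimes_kV]=l\,[\calO_F]$$
in $\pi_0L\calM(T)$. If $M$ is general then $M'$ is semisimple, so $M'$ is smoothable whenever $M$ is. In that case the whole computation takes place in $L\calS(T)$. Thus $\pi_0(E)[\calO_F^{-1}]$ is a group in both cases, and the first assertion follows from (\ref{subsec:telescopes}).

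By (\ref{subsec:frame}) we have $\calO_{B_1(M)}=\pi^*N$, with $N$ smoothable and equipped with a natural basis. The scaling deformation is therefore a natural homotopy from $\sigma$ to addition of $\calO_F^{\,b/e}$, and it preserves smoothability. These homotopies identify $L\calM^\infty$ and $L\calS^\infty$ with the rank zero parts of the two telescopes.
\end{proof}

\begin{prop}\label{prop:nisnevich}
If $X$ is smooth, then $K^{\sm}_X\ra K_X$ is an equivalence on henselian local rings of smooth schemes. The same holds for $\widetilde K^{\sm}_X\ra\widetilde K_X$.
\end{prop}

\begin{proof}
Let $A$ be such a ring. Families are of finite presentation, and smoothability is tested at the generic point. Hence the stalks in question are the group completions of $S=\calS(A)$ and $E=\calM(A)$. The space $S$ is a union of components of $E$. By Proposition (\ref{prop:cofinal}) every component of $E$ is carried into $S$ by adding a suitable point of $S$. It follows that
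$$H_*(S)[\pi_0(S)^{-1}]=H_*(E)[\pi_0(S)^{-1}]=H_*(E)[\pi_0(E)^{-1}].$$
The outer terms are the homology of $S^{\gp}$ and $E^{\gp}$ by \cite{MS}. A map of group-like $H$-spaces that is an isomorphism on homology is an equivalence.
\end{proof}

\section{The good component in the limit}

Here we compare subschemes with modules. The comparison passes through modules with generators, where the constructions of Section 2 provide an inverse up to stabilization.

\subsection{Modules with generators}
Let $\calQ^n(T)$ be the set of isomorphism classes of pairs $(M,m)$, where $M$ is a family of rank $n$ and $m=(m_0,\ldots,m_{r(n)})$ generates $M$ over $R_A$. Define $\sigma:\calQ^n\ra\calQ^{n^+}$ by
$$\sigma(M,m)=\big(\sigma(M),(m_0+1,m_1,\ldots,m_{r(n)},0,\ldots,0)\big),$$
where $1$ is the unit of $\calO_{B_1(M)}$. The new tuple generates, because the two summands of $\sigma(M)$ have disjoint supports. Let $\calQ^\infty$ be the colimit, and let $\calQ^n_{\sm}$ and $\calQ^\infty_{\sm}$ be the subpresheaves where $M$ is smoothable. The maps
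$$\iota:\calH^n_X\ra\calQ^n,\qquad \iota(Z)=\big(\calO_Z,(1,0,\ldots,0)\big),$$
commute with $\sigma$ and take $\calG^n_X$ into $\calQ^n_{\sm}$.

\begin{lemma}\label{lem:generators}
The forgetful maps $\calQ^\infty\ra\calM^\infty$ and $\calQ^\infty_{\sm}\ra\calS^\infty$ are $\A^1$-equivalences.
\end{lemma}

\begin{proof}
Colimits of presheaves are universal. It therefore suffices to show that the base change along any map $T\ra\calM^\infty$ is an $\A^1$-equivalence onto $T$. Such a map is given by a family $M$ of some rank $n_j$. Suppose that $M$ is generated by $a$ elements. Then so is every $\sigma^i(M)$. The base change is the colimit of the presheaves $Q_i$ over $T$ of generating tuples of $\sigma^i(M)$.

Given $i$, take $i'$ with $r(n_{j+i'})\geq r(n_{j+i})+a$. The map $Q_i\ra Q_{i'}$ sends a tuple to one of the form $(v,0)$, whose last $a$ entries are zero. Let $u$ be a fixed tuple of $a$ generators of $\sigma^{i'}(M)$. The tuples $(v,tu)$ and $(tv,u)$ generate for all $t$. So $Q_i\ra Q_{i'}$ is $\A^1$-homotopic over $T$ to a map that factors through the section $(0,u)$. Hence the colimit is $\A^1$-equivalent to $T$.
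\end{proof}

\begin{lemma}\label{lem:interleave}
Let $f_j:Y_j\ra W_j$ be a map of sequences of spaces, with colimit $f:Y\ra W$. Assume that the components of $W$ are simple, and that there are maps $\alpha_j:W_j\ra Y_{j+1}$ with the following properties.
\begin{enumerate}
\item[\upshape(i)] The map $\alpha_jf_j$ is homotopic to the transition map $Y_j\ra Y_{j+1}$.
\item[\upshape(ii)] The composite of $f_{j+1}\alpha_j$ with $W_{j+1}\ra W$ is homotopic to the canonical map $W_j\ra W$.
\end{enumerate}
Then $f$ is an equivalence.
\end{lemma}

\begin{proof}
By (i) the map $f$ is injective on $\pi_0$ and on all homotopy groups, and by (ii) it is surjective on $\pi_0$. Let $y\in Y_j$, and let $\delta\in\pi_q(W_j,f_j(y))$ with $q\geq1$. Transport $\alpha_j(\delta)$ along the homotopy in (i) to a class $\gamma$ based at the image of $y$. By (ii) the classes $f(\gamma)$ and $\delta$ are freely homotopic in $W$. They are equal, since the components of $W$ are simple. Thus $f$ is surjective on homotopy groups.
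\end{proof}

\begin{thm}\label{thm:modules}
Let $X$ be as in (\ref{subsec:notation}). The maps
$$\calG^\infty_X\ra\calS^\infty\qquad\text{and}\qquad\calH^\infty_X\ra\calM^\infty$$
given by $Z\mapsto\calO_Z$ are $\A^1$-equivalences.
\end{thm}

\begin{proof}
Fix $T$. We apply Lemma (\ref{lem:interleave}) to
$$\iota:L\calG^{n_j}_X(T)\ra L\calQ^{n_j}_{\sm}(T).$$
By Lemma (\ref{lem:generators}) the colimit of the targets is $L\calS^\infty(T)$. Its components are simple by Proposition (\ref{prop:completion}). By Proposition (\ref{prop:alpha}) the construction $\alpha$ is a map from $\calQ^n_{\sm}$ to $\calG^{n^+}_X$. Condition (i) is Proposition (\ref{prop:moving}).

Condition (ii) may be checked after forgetting the generators. The splitting deformation of \eqref{eq:extension} joins $\calO_{\alpha(M,m)}$ to $M\oplus\calO_{B_0(M)}$. The family $M\oplus\calO_{B_s(M)}$ joins this module to $\sigma(M)$. Both deformations are natural in $(M,m)$, and both are smoothable.

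This proves the first assertion. The proof of the second is the same, with the references to smoothability omitted.
\end{proof}

\begin{thm}\label{thm:main}
Let $X$ be a smooth, geometrically integral affine variety of dimension at least two over a field. Then the maps
$$\calG^\infty_X\ra\calH^\infty_X\ra L\widetilde K_X$$
are motivic equivalences. The first is the inclusion, and the second sends a subscheme $Z$ of rank $n$ to $[\calO_Z]-(n/e)[\calO_F]$.
\end{thm}

\begin{proof}
By Theorem (\ref{thm:modules}) and Proposition (\ref{prop:completion}), the map $L\calG^\infty_X\ra L\calH^\infty_X$ is identified with $L\widetilde K^{\sm}_X\ra L\widetilde K_X$. The latter is a motivic equivalence by Proposition (\ref{prop:nisnevich}).
\end{proof}

In particular the motivic homotopy type of $\calG^\infty_X$ does not depend on the choice of $\pi$.

\begin{cor}\label{cor:cone}
Let $X$ be as in (\ref{subsec:notation}), and assume that $R=\bigoplus_{i\geq0}R_i$ is graded with $R_0=k$. Then the tautological bundles induce equivalences
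$$L\calG^\infty_X\simeq L\calH^\infty_X\simeq L\BGL .$$
This applies in particular to $X=\A^d$ for every $d\geq2$.
\end{cor}

\begin{proof}
Multiply the action of $R_i$ on a family by $t^i$. This deformation respects direct sums and smoothability. At $t=0$ it gives the underlying vector bundle, placed at the vertex of $X$. Hence the forgetful maps from $\calS$ and $\calM$ to the monoid of vector bundles are $\A^1$-equivalences. The rank zero part of the group completion of that monoid is $\A^1$-equivalent to $\BGL$, by (\ref{subsec:telescopes}). Now use Theorem (\ref{thm:modules}) and Proposition (\ref{prop:completion}).
\end{proof}

\begin{cor}
Let $k=\C$, and let $X$ be as in Theorem (\ref{thm:main}) or Corollary (\ref{cor:cone}). Then the map
$$\operatorname{hocolim}_j\calG^{n_j}_X(\C)\ra\operatorname{hocolim}_j\calH^{n_j}_X(\C)$$
is a weak homotopy equivalence. In the graded case both spaces are equivalent to $BU$.
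\end{cor}

\begin{proof}
Topological realization preserves homotopy colimits and inverts motivic equivalences \cite{DI}. The realization of a presheaf on affine $\C$-schemes of finite type is unchanged by restriction to smooth schemes \cite[Sect.~3.4]{Bl}. So the presheaves represented by $\calG^n_X$ and $\calH^n_X$ realize to their spaces of complex points.
\end{proof}

For affine space a single stabilization already removes everything that does not come from the tautological bundle.

\begin{prop}
Let $X=\A^d$. The morphism $\sigma:\calG^n_X\ra\calG^{n^+}_X$ is joined by a chain of $\A^1$-homotopies to a morphism that factors through the Grassmannian of rank $n$ quotients of $k^{r+1}$. The universal quotient pulls back to the tautological bundle. Consequently, over $\C$, the map $\sigma$ is trivial on fundamental groups, and its image in $H^*(\calG^n_X(\C),\Z)$ consists of polynomials in the tautological Chern classes.
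\end{prop}

\begin{proof}
The $r$ monomials $\mu_1,\ldots,\mu_r$ of degree less than $n$ span $\calO_Z$ as a vector bundle. By Proposition (\ref{prop:moving}), $\sigma$ is homotopic to $\alpha\iota$. Deform the tuple $(1,0,\ldots,0)$ linearly to $(1,\mu_1,\ldots,\mu_r)$. Then keep this tuple of sections fixed, and scale the action of the coordinates to zero. The resulting module with generators depends only on the quotient $\calO^{r+1}\ra\calO_Z$ of vector bundles. All modules involved are smoothable, so by Proposition (\ref{prop:alpha}) applying $\alpha$ gives homotopies inside $\calG^{n^+}_X$.
\end{proof}

\begin{rem}
For $X=\C^d$ the map $\sigma$ is homotopic to the usual stabilization of configuration spaces. Indeed, first shrink $Z$ into a small ball around the origin. The added subscheme then stays outside the ball while the polynomials $p_i$ are moved linearly to $n$-th powers of the variable. It is now independent of $Z$, and a small deformation makes it reduced.

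The assumption $d\geq2$ is necessary, as $\calG^n_{\A^1}=\A^n$ is contractible. It entered through the ideal $\fa$, whose number of generators must be unbounded.
\end{rem}

\section{Comparison with $\kgl$-homology}

In this last section $k$ has characteristic zero. We compare modules with finite flat correspondences, whose group completion is known.

\subsection{Finite flat correspondences}\label{subsec:corr}
For $T=\Spec(A)$ let $\calA(T)$ be the groupoid of commutative $R_A$-algebras that are finitely generated and projective over $A$. These are the finite flat correspondences from $T$ to $X$, and they form a commutative monoid under products of algebras.

Bachmann proved that group-like motivic spaces with finite flat transfers embed fully faithfully in motivic spectra with such transfers. Using \cite{HJNTY}, he also showed that in characteristic zero these spectra are the modules over $\kgl$ \cite[Sect.~4]{Ba}. For smooth $X$ this gives a motivic equivalence
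\begin{equation}\label{eq:bachmann}
\calA^{\gp}\simeq\Omega^\infty(\kgl\wedge\Sigma^\infty X_+),
\end{equation}
where loops and suspensions are taken with respect to $\mathbf{P}^1$.

\begin{prop}\label{prop:algebras}
The forgetful map $\calA^{\gp}\ra K_X$ is an $\A^1$-equivalence.
\end{prop}

\begin{proof}
Both sides take finite disjoint unions to products, so it is enough to evaluate on a connected $T$. For a family $M$ of rank $n\geq1$ put $C(M)=P^{-1}(0)$, with $P$ formed from the characteristic polynomials as in (\ref{subsec:frame}). Then $M$ is a module over $\calO_{C(M)}$. Let $\beta(M)=\calO_{C(M)}\oplus M$ be the trivial square zero extension.

The algebra $\calO_{C(M)}$ is naturally homotopic to $\calO_F^{\,n^d}$. To see this, move each $p_i$ linearly to the polynomial with roots $1,\ldots,n$. The result is a product of $n^d$ fibers of $\pi$ over rational points, and each factor can be moved along a line to $\calO_F$. In particular the underlying module of $\beta(M)$ is homotopic to $M\oplus\calO_F^{\,n^d}$.

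If $D$ is an algebra of rank $n$, consider the multiplication
$$(c,a)\cdot(c',a')=(cc',\,ca'+c'a+t\,aa')$$
on $\calO_{C(D)}\oplus D$. At $t=0$ this algebra is $\beta(D)$. At $t=1$ it is isomorphic to $\calO_{C(D)}\times D$, by $(c,a)\mapsto(c,c+a)$. Thus $\beta(D)$ is homotopic to $D\times\calO_F^{\,n^d}$.

Start with any positive rank, and pass repeatedly from rank $n$ to rank $n+en^d$. Then $\beta$ satisfies the conditions of Lemma (\ref{lem:interleave}) for the forgetful map. Together with Proposition (\ref{prop:completion}) this shows that
$$\tel_{\calO_F}L\calA(T)\ra\tel_{\calO_F}L\calM(T)\simeq LK_X(T)$$
is an equivalence. So the source has abelian fundamental groups, and its monoid of components is a group. An acyclic map from a space with abelian fundamental groups is an equivalence. By (\ref{subsec:telescopes}) the source is therefore $L\calA^{\gp}(T)$.
\end{proof}

\begin{thm}\label{thm:kgl}
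Let $X$ be a smooth, geometrically integral affine variety of dimension at least two over a field of characteristic zero. Then $\calG^\infty_X$ is motivically equivalent to the degree zero part of $\Omega^\infty(\kgl\wedge\Sigma^\infty X_+)$.
\end{thm}

\begin{proof}
Proposition (\ref{prop:algebras}) and \eqref{eq:bachmann} identify $K_X$ motivically with $\Omega^\infty(\kgl\wedge\Sigma^\infty X_+)$, with rank corresponding to degree. Locally in the Zariski topology $K_X$ is the disjoint union of its parts of constant rank, and motivic localization preserves this decomposition. The result now follows from Theorem (\ref{thm:main}).
\end{proof}

\end{document}
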